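\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\vs}{\varsigma}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\K}{\mathscr K}
\newcommand{\ccP}{\mathscr P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\tr}{\operatorname{tr}}

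\title{Rough solutions of the Einstein-Euler-Entropy system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct developments of initial data for the Einstein-Euler-Entropy system whose metric and fluid variables lie in the uniformly local Sobolev space $H^s_{ul}$, $s>13/6$, and whose vorticity and entropy gradient are H\"older continuous. The equation of state is general and the Cauchy surface need not be compact. Earlier theorems for the coupled system require $s>5/2$, in which case the H\"older condition is automatic. We also show that, for a fluid on flat space-time, the accompanying estimate is false when $2<s<(1+\sqrt{57})/4\approx 2.137$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Perfect fluids are the standard description of matter in relativistic astrophysics and cosmology. Their Cauchy problem was solved by Choquet-Bruhat \cite{CB} and, with entropy, by Lichnerowicz \cite{Lich}. Disconzi \cite{D} gave a Lagrangian proof, valid on compact and non-compact Cauchy surfaces, for an initial metric in $H^{s+1}_{ul}$ and fluid variables in $H^s_{ul}$, with $s>7/2$.

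The lowest regularity available for the coupled system appears to be that of Brauer and Karp \cite{BK}. They treat asymptotically flat barotropic fluids, whose density may vanish, with metric and fluid in weighted $H^s$ spaces, $s>5/2$. This is the exponent of Hughes, Kato and Marsden \cite{HKM}, above which first derivatives are bounded by Sobolev embedding. We know of no existence theorem below it, except under symmetry (see \cite{LL} and its references) or for irrotational stiff fluids, which are scalar fields.

Much more is known about the two halves of the system taken separately.

(i) For quasilinear wave equations, which include the vacuum Einstein equations in wave gauge, Strichartz estimates lower the exponent to $s>9/4$ (Bahouri and Chemin \cite{BC}, and Tataru), to $s>13/6$ (Tataru \cite{T}), and to $s>2$ (Smith and Tataru \cite{ST}, and Klainerman and Rodnianski \cite{KR} in the vacuum case). See also \cite{KRS}. These results concern a single characteristic cone.

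(ii) A fluid carries sound waves, but also vorticity and entropy, which do not disperse. Rough non-relativistic flows were studied by Disconzi, Luo, Mazzone and Speck \cite{DLMS}, Wang \cite{W}, and Andersson and Zhang \cite{AZ}. Flows on Minkowski space were studied by Yu \cite{Yu} and Zhang \cite{Z}. These authors reach $s>2$, at the price of requiring at least $H^2$ for the vorticity and $H^3$ for the entropy. With vorticity in $H^{3/2+}$ and entropy in $H^{5/2+}$, the result of \cite{AZ} requires $s=5/2$.

Coupling the two brings in further difficulties. There are two cones, both rough. The Euler equations contain Christoffel symbols, which have one derivative less than we wish to propagate for the fluid. Finally, smoothing the data destroys the constraints, so that cancellations which rely on the Einstein equations are not available for approximate solutions. This leads to the following question.

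\emph{Can the Einstein-Euler-Entropy system be solved, without symmetry and for a general equation of state, when neither the metric nor the fluid is initially in $H^{5/2}$, or even Lipschitz?}

Theorem \ref{main} answers it affirmatively for $s>13/6$. The vorticity and the entropy gradient are required to be H\"older continuous, with an arbitrarily small exponent, but they need no additional Sobolev regularity. Hence the theorem covers data outside the scope of \cite{Yu,Z} even on Minkowski space, although it does not contain those results. Theorem \ref{counter} shows that in this class of data the exponent $13/6\approx2.167$ cannot be lowered by as much as $0.03$ without losing the estimate of theorem \ref{main}, at least for zero gravitational coupling.

Several ideas are borrowed. The splitting of a fluid into wave, transport and div-curl parts follows Luk and Speck \cite{LS} and Disconzi and Speck \cite{DS}, and the use of Schauder estimates for the transported part follows \cite{DLMS}. The vorticity equation is classical \cite{Lich}. The dispersive input is Tataru's theorem \cite{T}, and Strichartz estimates are applied to differences of solutions as in \cite{ST}. Adding gauge terms to matter equations is a familiar device (cf.\ \cite{RS}). Theorem \ref{counter} adapts the linear examples of Smith and Sogge \cite{SS} and Smith and Tataru \cite{ST0}.

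The main point of our proof is the choice of reduced system. For it, the pressure satisfies a wave equation whose source contains no second derivatives, \emph{whether or not the constraints hold}. No wave equation for the velocity or the density is used, and so derivatives of the vorticity and of the entropy gradient never appear as sources.

\subsection{Outline of the paper and notation.}
Section \ref{setting} contains the equations and the two theorems. The gauge and the reduced system are described in section \ref{gauge}. Theorem \ref{main} is proved in section \ref{proof1}, and theorem \ref{counter} in section \ref{proof2}. Section \ref{further} discusses what remains open. Function spaces and linear estimates are collected in the appendices, which may be read before section \ref{proof1}.

\begin{notation}
Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$, with $x^0=t$. We write $D$ for the spatial coordinate derivatives, $\pa=(\pa_t,D)$, and $\nabla$ for the Levi-Civita connection of $g$. Throughout, $(\Si,\gamma)$ is a smooth Riemannian three-manifold of bounded geometry, for instance a closed one. The uniformly local norms are defined in appendix \ref{spaces}.
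\end{notation}

\section{The basic setting and the main results.}\label{setting}

We use the signature $(-+++)$, opposite to that of \cite{D}. The Einstein equations with a perfect fluid source are
\begin{equation}\label{einstein}
R_{\al\be}-\tfrac12Rg_{\al\be}=\K T_{\al\be},\qquad T_{\al\be}=(p+\varrho)u_\al u_\be+pg_{\al\be},
\end{equation}
where $u$ is a future-directed unit time-like vector field and $\K\ge0$ is a constant. We put $\Pi_{\al\be}=g_{\al\be}+u_\al u_\be$.

\subsection{Thermodynamic relations.}
The independent variables are the rest mass density $r$ and the specific entropy $\vs$. The equation of state $\varrho=\ccP(r,\vs)$ is a smooth function. It determines the specific enthalpy, the pressure, the temperature and the sound speed:
\[
h=\pa_r\ccP,\qquad p=rh-\varrho,\qquad \theta=r^{-1}\pa_\vs\ccP,\qquad \nu^2=h^{-1}\pa_rp .
\]
These definitions imply
\begin{equation}\label{firstlaw}
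dh=r^{-1}dp+\theta\,d\vs .
\end{equation}
Let $\cO$ be the open set of states $(r,\vs)$ at which $r$, $h$ and $\nu^2$ are positive.

\subsection{The Einstein-Euler-Entropy system.}
The system consists of \eqref{einstein} and
\begin{align}
u^\al\pa_\al\vs&=0,\label{entropy}\\
rh\,u^\al\nabla_\al u_\be+\Pi^\al_\be\pa_\al p&=0,\label{momentum}\\
\nabla_\al(ru^\al)&=0.\label{mass}
\end{align}
Equations \eqref{firstlaw}, \eqref{entropy} and \eqref{momentum} alone give
\begin{equation}\label{divT}
\nabla^\al T_{\al\be}=h\,u_\be\nabla_\al(ru^\al).
\end{equation}

\begin{defi}
An \emph{initial data set} on $\Si$ consists of a Riemannian metric $g_0$, a symmetric two-tensor $\kappa$, a map $(r_0,\vs_0):\Si\to\cO$ and a one-form $v_0$, such that
\begin{equation}\label{constraints}
\begin{split}
R_{g_0}-|\kappa|^2+(\tr\kappa)^2&=2\K\big(r_0h_0(1+|v_0|^2)-p_0\big),\\
\operatorname{div}\kappa-d\tr\kappa&=-\K r_0h_0\sqrt{1+|v_0|^2}\;v_0,
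\end{split}
\end{equation}
all operations being those of $g_0$. A \emph{development} is a solution of the system on $[0,T]\times\Si$ for which $\{t=0\}$ has induced metric $g_0$ and second fundamental form $\kappa$, and on which $(r,\vs,v)=(r_0,\vs_0,v_0)$ at $t=0$. Here $v=u_i\,dx^i$ is the one-form that $u$ induces on the slices $\{t\}\times\Si$.
\end{defi}

The \emph{vorticity} is the spatial two-form $\omega_{ij}=\pa_i(hv_j)-\pa_j(hv_i)$. We write
\[
U=(r,\vs,v),\qquad \Phi=(g,U),\qquad Z=(D\vs,\omega).
\]
The initial value $Z_0=(d\vs_0,d(h_0v_0))$ is determined by the data.

\begin{theorem}\label{main}
Let $s>\frac{13}6$ and $0<\de<\min\{s-\frac{13}6,\frac12\}$. Consider an initial data set such that $(r_0,\vs_0)$ takes values in a compact set $\cO_0\subset\cO$ and, for some $c,M>0$,
\begin{gather}
g_0\ge c\gamma,\qquad \nu_0^2|v_0|^2\le(1-c)(1+|v_0|^2),\label{H1}\\
\|(g_0,r_0,\vs_0,v_0)\|_{H^s_{ul}}+\|\kappa\|_{H^{s-1}_{ul}}+\|Z_0\|_{C^\de_{ul}}\le M.\label{H2}
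\end{gather}
Then there are $T,C>0$, depending only on $s,\de,c,M,\cO_0,\ccP,\K$ and $(\Si,\gamma)$, and a development on $[0,T]\times\Si$ with the following properties.

\textup{(a)} $\Phi$ and $u$ belong to $C^0([0,T],H^s_{loc})\cap C^1([0,T],H^{s-1}_{loc})$, $g\in C^2([0,T],H^{s-2}_{loc})$, and
\begin{equation}\label{mainest}
\|\Phi\|_{L^\infty H^s_{ul}}+\|\pa\Phi\|_{L^\infty H^{s-1}_{ul}}+\|\pa\Phi\|_{L^2C^\de_{ul}}+\|Z\|_{L^\infty C^\de_{ul}}\le C.
\end{equation}
The state $(r,\vs)$ stays in a compact subset of $\cO$, and $\vs\ge\inf\vs_0$.

\textup{(b)} Let $s\le m\le m'\le m+1$. If $(r_0,\vs_0,v_0)\in H^m_{ul}$ and $(g_0,\kappa)\in H^{m'}_{ul}\times H^{m'-1}_{ul}$, then on the same time interval $(U,\pa_tU)$ is bounded in $H^m_{ul}\times H^{m-1}_{ul}$ and $(g,\pa_tg,\pa_t^2g)$ is bounded in $H^{m'}_{ul}\times H^{m'-1}_{ul}\times H^{m'-2}_{ul}$. Both are continuous in time with values in the corresponding local spaces.

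\textup{(c)} The development satisfies the gauge conditions $H=0$ and \eqref{gaugedata}. In this gauge it is unique, and it depends on the data in a Lipschitz way in a weaker norm, in the sense of proposition \ref{difference}.
\end{theorem}

\begin{rema}
The second inequality in \eqref{H1} says that $\Si$ is space-like for sound waves. It holds for some $c>0$ whenever the causality condition $\nu_0\le1$ does. If $s>5/2$, the condition on $Z_0$ holds for small $\de$ by Sobolev embedding. The setting of \cite{D} is the case $m>7/2$, $m'=m+1$ of (b). On continuity in time for non-compact $\Si$, see section \ref{further}.
\end{rema}

The second theorem concerns the case $\K=0$, with $\Si=(\RR/10\mathbb Z)^3$ and $g$ the flat product metric. The set $\cA$ of states at which the equations are hyperbolic is defined in section \ref{gaugefix}.

\begin{theorem}\label{counter}
Let $(r_*,\vs_*)\in\cO$ be a state at which $(\pa\nu/\pa\vs)_p\ne0$, and let
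\begin{equation}\label{range}
2<s\le\sigma<3,\qquad s<\frac32+\frac2{\sigma+1}.
\end{equation}
There are smooth data $U_n(0)$, with $\omega_n(0)=0$, such that
\[
U_n(0)\to(r_*,\vs_*,0)\ \text{ in }H^s,\qquad \vs_n(0)\to\vs_*\ \text{ in }H^\sigma\cap C^{1,\sigma-2},
\]
and with the following property. For no $T>0$ and $q>1$ do these data have solutions of \eqref{entropy}--\eqref{mass} on $[0,T]\times\Si$ that take values in a fixed compact subset of $\cA$ and satisfy $\sup_n\|\pa U_n\|_{L^qL^\infty}<\infty$.
\end{theorem}

\begin{rema}
For $\sigma=s$, condition \eqref{range} reads $2<s<(1+\sqrt{57})/4$. In this range \eqref{mainest} therefore fails for every $0<\de\le s-2$. The hypothesis on $\nu$ holds at every state of the ideal gas $\ccP=r+e^\vs r^{\Gamma}/(\Gamma-1)$, $\Gamma>1$.
\end{rema}

\section{The Einstein-Euler-Entropy system in wave gauge.}\label{gauge}

\subsection{Gauge fixing.}\label{gaugefix}
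Let $\Gamma$ and $\widehat\Gamma$ be the Christoffel symbols of $g$ and of $-dt^2+\gamma$. The wave gauge (see \cite{CBbook}) is the vanishing of the vector field
\[
H^\la=g^{\al\be}(\Gamma^\la_{\al\be}-\widehat\Gamma^\la_{\al\be}).
\]

If the slices are space-like, with induced metric $\bar g$ and future unit normal $n$, then $u=(1+|v|_{\bar g}^2)^{1/2}n+\bar g^{ij}v_j\pa_i$. We take this as the definition of $u$, which is thus a smooth function of $\Phi$ and has unit length. The inverse acoustic metric is
\[
G^{\al\be}=\Pi^{\al\be}-\nu^{-2}u^\al u^\be .
\]
Let $\cA$ be the open set of values of the components of $\Phi$ for which $g$ is Lorentzian, $(g_{ij})>0$, $(r,\vs)\in\cO$ and $G^{00}<0$. On $\cA$ define
\[
V^i=\frac{u^i}{u^0},\qquad \cV=\pa_t+V^i\pa_i,\qquad \vartheta^i=dx^i-V^idt,
\]
\[
X^{i\al}=g^{\al\be}\vartheta^i_\be,\qquad a^{ij}=g^{\al\be}\vartheta^i_\al\vartheta^j_\be .
\]
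The $\vartheta^i$ annihilate $u$, so $(a^{ij})$ is positive definite. Every covector $\xi$ annihilating $u$ equals $\xi_j\vartheta^j$.

\begin{notation}
In a chart of appendix \ref{spaces}, $F$ stands for any array of smooth functions of $x$ and $\Phi\in\cA$ whose derivatives of each order are bounded, uniformly in the chart, when $\Phi$ ranges over a compact subset of $\cA$. The symbol $\cQ$ stands for any expression $F\,\pa\Phi\,\pa\Phi+F\,\pa\Phi+F$. Data and solutions are called \emph{smooth} if their derivatives of each order are bounded uniformly in the chart and $\Phi$ takes values in a compact subset of $\cA$.
\end{notation}

\subsection{The reduced system of equations.}
The \emph{reduced system} consists of \eqref{entropy}, \eqref{momentum} and
\begin{align}
R_{\al\be}-\nabla_{(\al}H_{\be)}&=\K\big(T_{\al\be}-\tfrac12T^\mu_{\ \mu}\,g_{\al\be}\big),\label{redE}\\
\nabla_\al(ru^\al)+rH_\al u^\al&=0.\label{redmass}
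\end{align}
As is well known, \eqref{redE} has the form
\begin{equation}\label{waveg}
g^{\la\mu}\pa_\la\pa_\mu g_{\al\be}=Q_{\al\be}(x,g,\pa g)+F,
\end{equation}
where $Q$ is a polynomial of degree two in $\pa g$. By \eqref{entropy} we have $u(p)=h\nu^2u(r)$, so that \eqref{redmass} becomes
\begin{equation}\label{redmass2}
\frac{1}{rh\nu^2}u^\al\pa_\al p+g^{\al\be}\pa_\al u_\be=g^{\al\be}\widehat\Gamma^\la_{\al\be}u_\la .
\end{equation}
The purpose of the term $rH_\al u^\al$ is to remove the Christoffel symbols of $g$ from this equation.

\begin{lemma}\label{symmetric}
Equations \eqref{entropy}, \eqref{momentum} and \eqref{redmass} are equivalent to a system
\begin{equation}\label{sym}
A^\al(\Phi)\pa_\al U=F\,\pa g+F,
\end{equation}
with $A^\al$ symmetric and $A^0$ positive definite on $\cA$.
\end{lemma}

\begin{proof}
We have $\nabla_\al u_\be=\vartheta^j_\be\nabla_\al u_j$. The left side of \eqref{momentum} annihilates $u$, so it vanishes if and only if its contractions with the $X^i$ do. The equations are therefore equivalent to \eqref{entropy} and
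\begin{equation}\label{sym2}
\begin{split}
(rh\nu^2)^{-1}u^\al\pa_\al p+X^{j\al}\pa_\al v_j&=F\,\pa g+F,\\
rh\,a^{ij}u^\al\pa_\al v_j+X^{i\al}\pa_\al p&=F\,\pa g .
\end{split}
\end{equation}
This system is symmetric in $(p,\vs,v)$. Since $(a^{-1})_{ij}X^{i\al}X^{j\be}=\Pi^{\al\be}$, the Schur complement of the block $rhu^0a^{ij}$ in the coefficient of $\pa_t$ in \eqref{sym2} is $-G^{00}/(rhu^0)>0$. Now pass to the unknown $U$ and multiply by the transpose of the Jacobian of $U\mapsto(p,\vs,v)$, which is invertible because $\pa_rp>0$.
\end{proof}

The right side of \eqref{sym} is only in $H^{s-1}$, so \eqref{sym} does not yield an $H^s$ estimate. We use instead the following equations for
\[
Y=(\pa g,\pa p,Z).
\]
Notice that $Y=F\,\pa\Phi$.

\begin{lemma}\label{structure}
Every smooth solution of the reduced system satisfies
\begin{gather}
G^{\al\be}\pa_\al\pa_\be p=\cQ,\label{wavep}\\
\cV Z=F\,\pa\Phi\,Z,\label{transZ}\\
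a^{ij}\pa_iv_j=FY+F,\qquad \pa_iv_j-\pa_jv_i=FY,\label{divcurl}\\
\pa\Phi=FY+F\,Dv+F.\label{algebraic}
\end{gather}
\end{lemma}

\begin{proof}
In coordinates, \eqref{momentum} reads
\begin{equation}\label{mom2}
u^\al\pa_\al u_\be+(rh)^{-1}\Pi^\al_\be\pa_\al p=\tfrac12u^\la u^\mu\pa_\be g_{\la\mu}.
\end{equation}
Apply $g^{\be\sigma}\pa_\sigma$ to \eqref{mom2}, apply $u^\sigma\pa_\sigma$ to \eqref{redmass2}, and subtract. The second derivatives of $u$ cancel, leaving
\[
(rh)^{-1}G^{\al\be}\pa_\al\pa_\be p=\tfrac12u^\la u^\mu g^{\al\be}\pa_\al\pa_\be g_{\la\mu}+\cQ .
\]
Together with \eqref{waveg}, this gives \eqref{wavep}.

Let $\Omega=d(hu_\al dx^\al)$, a space-time two-form with $\Omega_{ij}=\omega_{ij}$. By \eqref{firstlaw}, \eqref{entropy} and \eqref{momentum},
\[
u^\al\Omega_{\al\be}=hu^\al\nabla_\al u_\be+\Pi^\al_\be\pa_\al h=\theta\,\pa_\be\vs .
\]
Cartan's formula gives $\mathcal L_\cV\Omega=d(\theta/u^0)\wedge d\vs$. As the time component of $\cV$ is constant, the spatial part of this identity is
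\[
\cV\omega_{ij}=-\omega_{kj}\pa_iV^k-\omega_{ik}\pa_jV^k+\pa_i(\theta/u^0)\pa_j\vs-\pa_j(\theta/u^0)\pa_i\vs .
\]
Also $\cV\pa_i\vs=-\pa_iV^k\pa_k\vs$. This proves \eqref{transZ}.

By \eqref{mom2}, $\cV v=FY$. Since $X^{j\al}\pa_\al=X^{j0}\cV+a^{ij}\pa_i$, the first equation of \eqref{sym2} gives the first equation of \eqref{divcurl}. The second follows from the definition of $\omega$ and \eqref{firstlaw}. Finally, \eqref{algebraic} follows from $\cV v=FY$, $\cV\vs=0$ and $h\nu^2\,\pa r=\pa p-(\pa_\vs p)\,\pa\vs$.
\end{proof}

\section{Proof of theorem \ref{main}.}\label{proof1}

In this section constants may depend on the quantities listed in theorem \ref{main}. They never depend on the chart.

\subsection{Initial data.}
Let $\widehat\nabla$ be the connection of $-dt^2+\gamma$. At $t=0$ we prescribe $U=(r_0,\vs_0,v_0)$ and
\begin{equation}\label{gaugedata}
\begin{gathered}
g=-dt^2+g_0,\qquad \pa_tg_{ij}=2\kappa_{ij},\qquad \pa_tg_{00}=-2\tr\kappa,\\
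\pa_tg_{0i}=g^{jk}\big(\widehat\nabla_jg_{ki}-\tfrac12\widehat\nabla_ig_{jk}\big).
\end{gathered}
\end{equation}
Since $H_\la=g^{\al\be}(\widehat\nabla_\al g_{\be\la}-\frac12\widehat\nabla_\la g_{\al\be})$, the last two conditions say that $H=0$ at $t=0$. At that time $G^{00}=|v_0|^2-\nu_0^{-2}(1+|v_0|^2)$. Hence, by \eqref{H1} and \eqref{H2}, $\Phi(0)$ takes values in a compact subset of $\cA$.

\begin{prop}\label{data}
There are a compact set $\cC_0\subset\cA$, a constant $M_0$, and smooth data $(\Phi_n(0),\pa_tg_n(0))$ converging to the above in $H^2_{ul}\times H^1_{ul}$, each of which satisfies
\begin{equation}\label{databound}
\Phi(0)\in\cC_0,\qquad \|\Phi(0)\|_{H^s_{ul}}+\|\pa_tg(0)\|_{H^{s-1}_{ul}}+\|Z(0)\|_{C^\de_{ul}}\le M_0 .
\end{equation}
Under the hypotheses of \textup{(b)} they are also bounded in the corresponding norms. For smooth solutions of the reduced system with these data, $H_n(0)=0$ and $\pa_tH_n(0)\to0$ in $L^2_{ul}$.
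\end{prop}

\begin{proof}
Let $\{\psi_j\}$ be a partition of unity subordinate to the balls $B_2$ of the charts, with uniformly bounded derivatives. Put $J_nf=\sum_j\psi_j\,(\rho_n*f)$, where $\rho_n\ge0$ is a standard mollifier acting on the components of $f$ in the $j$-th chart. The $J_n$ are uniformly bounded on each $H^m_{ul}$, and $J_nf\to f$ in $H^{m_1}_{ul}$ if $f\in H^m_{ul}$ and $0\le m_1<m$.

Apply $J_n$ to $g_0$, $\kappa$, $r_0$, $\vs_0$ and $w=h_0v_0$. Define $v_n=J_nw/h(J_nr_0,J_n\vs_0)$, and use \eqref{gaugedata}. Then
\[
\omega_n(0)=\sum_j\big(\psi_j\,\rho_n*dw+d\psi_j\wedge\rho_n*w\big)
\]
is bounded in $C^\de_{ul}$, because $dw$ and $w$ belong to that space. The other bounds and the convergence follow from \eqref{prod2} and \eqref{moser}, once finitely many $n$ are discarded.

By construction $H_n(0)=0$. Equation \eqref{redE} is equivalent to
\begin{equation}\label{redE2}
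R_{\al\be}-\tfrac12Rg_{\al\be}-\K T_{\al\be}=\nabla_{(\al}H_{\be)}-\tfrac12g_{\al\be}\nabla^\la H_\la .
\end{equation}
At $t=0$ the $(0,\be)$ component of the right side is $\frac12\pa_tH_\be$. By the Gauss and Codazzi equations, the same components of the left side are constant multiples of the differences between the two sides of \eqref{constraints}, evaluated on the mollified data. These differences tend to zero in $L^2_{ul}$, because the data converge in $H^2_{ul}\times H^1_{ul}$ to a solution of \eqref{constraints}.
\end{proof}

\subsection{Well-posedness of the reduced system.}
Fix a compact set $\cC\subset\cA$ containing $\cC_0$ in its interior. We first show that $Y$ controls all first derivatives.

\begin{lemma}\label{recover}
Suppose that, at some time, a smooth solution takes values in $\cC$ and satisfies $\|\Phi\|_{H^2_{ul}}+\|Y\|_{H^1_{ul}}\le L$. Then at that time, for $m\ge2$ and in every chart,
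\begin{align*}
\|\pa\Phi\|_{H^{m-1}_{ul}}&\le C_{m,L}(1+\|Y\|_{H^{m-1}_{ul}}),\\
\|\pa\Phi\|_{C^\de(B_1)}&\le C_L(1+\|Y\|_{C^\de(B_2)}).
\end{align*}
\end{lemma}

\begin{proof}
Apply lemma \ref{elliptic} to \eqref{divcurl} and insert the result in \eqref{algebraic}. As $H^2\subset C^{1/2}$, this proves the second estimate. Using \eqref{prod2} and \eqref{moser}, and taking the supremum over charts, it also gives
\[
\|\pa\Phi\|_{H^{m-1}_{ul}}\le C_{m,L}\big(1+\|Y\|_{H^{m-1}_{ul}}+\|\Phi\|_{H^{m-1/2}_{ul}}\big).
\]
Since $\Phi$ is bounded, the last norm is at most $\ve\|\pa\Phi\|_{H^{m-1}_{ul}}+C_{m,\ve}$, and it can be absorbed.
\end{proof}

We localize as follows. After division by $g^{00}$ and $G^{00}$, the operators in \eqref{waveg} and \eqref{wavep} have the form \eqref{P}, with $(b,e)=F$ and $e>0$. In a chart, with the cutoffs $\chi,\tilde\chi$ of appendix \ref{spaces}, we replace $(b,e)$ by $(\tilde\chi b,\tilde\chi e+(1-\tilde\chi)\mathrm{Id})$, and $V$ by $\tilde\chi V$. The new operators are defined on all of $\RR^3$ and agree with the old ones on the support of $\chi$. If $\Phi\in\cC$ and $\|\pa\Phi\|_{L^2C^\de_{ul}}\le B$, then on an interval $I$ with $|I|\le1$ the first derivatives of their coefficients have $L^1L^\infty$ norm at most $C(1+B)|I|^{1/2}$. Thus appendix \ref{linear} applies, with $\Lambda$ depending only on $\cC$, as soon as $|I|$ is small in terms of $B$.

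\begin{prop}\label{apriori}
There are $T,C>0$ such that all smooth data satisfying \eqref{databound} have a smooth solution of the reduced system on $[0,T]$, with values in $\cC$, which satisfies \eqref{mainest}. Moreover, for $s\le m\le m'\le m+1$, the norms
\begin{equation}\label{higher}
\|\pa\Phi\|_{L^\infty H^{m-1}_{ul}},\qquad \|(\pa(\chi p),\chi Z)\|_{\widetilde L^\infty H^{m-1}},\qquad \|\pa(\chi g)\|_{\widetilde L^\infty H^{m'-1}}
\end{equation}
are bounded in terms of $m$, $m'$, $\|U(0)\|_{H^m_{ul}}$ and $\|\pa g(0)\|_{H^{m'-1}_{ul}}$.
\end{prop}

\begin{proof}
Suppose that a smooth solution on $[0,T]$ satisfies
\begin{equation}\label{boot}
\Phi\in\cC,\qquad \|\pa\Phi\|_{L^\infty H^{s-1}_{ul}}+\|\pa\Phi\|_{L^2C^\de_{ul}}+\|Z\|_{L^\infty C^\de_{ul}}\le B,
\end{equation}
with $T\le1$ small in terms of $B$. Dependence on $B$ will be shown by a subscript. By \eqref{sym} and \eqref{prod2}, $\|\pa\Phi(0)\|_{H^{s-1}_{ul}}+\|Y(0)\|_{H^{s-1}_{ul}}\le C$.

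By \eqref{waveg}, \eqref{wavep} and \eqref{transZ}, the functions $\chi g$, $\chi p$ and $\chi Z$ solve the localized equations with sources of type $\cQ$ supported in $B_2$. For $m\ge s$, estimates \eqref{prod1}--\eqref{moser} give
\begin{equation}\label{Qest}
\|\cQ\|_{H^{m-1}}\le C_{m,B}(1+\|\pa\Phi\|_{L^\infty(B_3)})(1+\|\pa\Phi\|_{H^{m-1}_{ul}}).
\end{equation}
The right side also bounds the integrands containing $D\mathbf c$ and $DV$ in lemmas \ref{wave} and \ref{transport}. These lemmas therefore give, on any interval $I\subset[0,T]$ with left endpoint $t_0$,
\begin{multline}\label{key}
\|(\pa(\chi g),\pa(\chi p),\chi Z)\|_{\widetilde L^\infty_IH^{m-1}}\\
\le C_m\big(1+\|Y(t_0)\|_{H^{m-1}_{ul}}\big)+C_{m,B}|I|^{1/2}\big(1+\|\pa\Phi\|_{L^\infty_IH^{m-1}_{ul}}\big).
\end{multline}
For $m=s$, lemma \ref{wave} bounds the $L^2_IC^\de$ norms of $\pa(\chi g)$ and $\pa(\chi p)$ by the same quantity. The source of the equation for $\chi Z$ is $(F\,\pa\Phi+F)Z$, whose $L^1C^\de$ norm is at most $C_BT^{1/2}$. Taking $I=[0,T]$, we obtain
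\[
\|Y\|_{L^\infty H^{s-1}_{ul}}+\|Y\|_{L^2C^\de_{ul}}+\|Z\|_{L^\infty C^\de_{ul}}\le C+C_BT^{1/2}.
\]
Interpolation between $L^2$ and $H^s$ gives $\|\Phi(t)-\Phi(0)\|_{H^2_{ul}}\le C_BT^{1-2/s}$.

If $T$ is small in terms of $B$, it follows that $\Phi$ stays in a compact subset of the interior of $\cC$, and that lemma \ref{recover} applies with $L$ independent of $B$. The sum in \eqref{boot} is then at most a constant $C_1$ independent of $B$, which we may take larger than the value of that sum for $T=0$. Choose $B=2C_1$, and then choose $T$. By continuity, every smooth solution satisfies \eqref{boot} on the part of $[0,T]$ where it exists.

Now $B$ and $L$ are fixed. For $m\ge s$, combine \eqref{key} with lemma \ref{recover}. If $|I|$ is small in terms of $m$, the last term of \eqref{key} is absorbed. Iterating over finitely many intervals bounds the norms \eqref{higher} when $m'=m$. In \eqref{waveg} the principal coefficients and $Q$ involve only the metric, and $F$ is now bounded in $H^m_{ul}\subset H^{m'-1}_{ul}$. Hence \eqref{key} holds for $\pa(\chi g)$ alone, with $m$ replaced by $m'$, with $Y$ and $\pa\Phi$ replaced by $\pa g$, and with constants depending on the bound just obtained. The same iteration gives the last bound in \eqref{higher}.

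It remains to see that the solution exists up to time $T$. By \eqref{waveg} and lemma \ref{symmetric}, the reduced system can be written as a first order symmetric hyperbolic system for $(g,\pa g,U)$. We apply the classical theory \cite{Kato,Majda} in charts and glue by finite speed of propagation. This gives a smooth solution for a time bounded below in terms of the $H^3_{ul}$ norm of $(g,\pa g,U)$ and of a compact subset of $\cA$ containing the initial values. Both are under control, by \eqref{boot} and by \eqref{higher} with $m\ge4$. So the solution extends to $[0,T]$.
\end{proof}

For two solutions $\Phi$ and $\Phi'$, put
\[
\cD(t)=\|(g-g')(t)\|_{H^1_{ul}}+\|\pa_t(g-g')(t)\|_{L^2_{ul}}+\|(U-U')(t)\|_{L^2_{ul}} .
\]

\begin{prop}\label{difference}
Let $\Phi$ and $\Phi'$ solve the reduced system on $[0,T]$ and take values in a compact subset of $\cA$. Suppose that $\pa\Phi$ and $\pa\Phi'$ have norm at most $B$ in $L^\infty H^{s-1}_{ul}\cap L^2C^\de_{ul}$. Then $\sup_t\cD(t)\le C\cD(0)$, where $C$ depends on $B$, $T$ and the compact set.
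\end{prop}

\begin{proof}
Let $k=g-g'$ and $W=1+|\pa\Phi|+|\pa\Phi'|$. Let $P$ be the localized wave operator of $g$. The normalized operators of $g$ and $g'$ have the same coefficient of $\pa_t^2$. Hence \eqref{waveg} and \eqref{sym} give, on $B_2$,
\begin{align}
|P(\chi k)|&\le C\big(|\chi k|\,|D(\tilde\chi\pa g')|+W|\pa k|+W^2|k|+|U-U'|\big),\label{diffg}\\
|A^\al(\Phi)\pa_\al(\chi(U-U'))|&\le C\big(W|\Phi-\Phi'|+|\pa k|\big).\label{diffU}
\end{align}
On a short interval $I$ with left endpoint $t_0$ we have $\|W\|_{L^1_IL^\infty}\le C|I|^{1/2}$ and
\[
\|W^2k\|_{L^1_IL^2}\le\|W\|_{L^1_IL^\infty}\|W\|_{L^\infty_IL^3}\|k\|_{L^\infty_IL^6}\le C|I|^{1/2}\sup_I\cD,
\]
all spatial norms being over $B_2$. Apply lemma \ref{potential} to \eqref{diffg}, and the $L^2$ energy inequality for symmetric hyperbolic systems to \eqref{diffU}. Taking the supremum over charts,
\[
\sup_I\cD\le C\cD(t_0)+C|I|^{1/2}\sup_I\cD .
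\]
Take $|I|$ small and iterate.
\end{proof}

\begin{prop}\label{limit}
The solutions $\Phi_n$ with the data of proposition \ref{data} converge to a solution $\Phi$ of the reduced system on $[0,T]$. It has the data \eqref{gaugedata}, satisfies \eqref{mainest}, and has the regularity stated in \textup{(a)} and \textup{(b)}.
\end{prop}

\begin{proof}
By propositions \ref{apriori} and \ref{difference} and interpolation, $(\Phi_n,\pa_tg_n)$ converges in $C^0([0,T],H^2_{ul}\times H^1_{ul})$. By \eqref{sym} and \eqref{waveg}, $(\pa_tU_n,\pa_t^2g_n)$ converges in $C^0([0,T],H^1_{ul}\times L^2_{ul})$. So the limit satisfies the reduced system, as well as \eqref{divcurl} and \eqref{algebraic}. The bounds \eqref{mainest} and \eqref{higher} pass to the limit by lower semicontinuity and Fatou's lemma.

We prove continuity in time in the setting of (b), which for $m=m'=s$ covers (a). Each dyadic block of $\pa(\chi g)$, $\pa(\chi p)$ and $\chi Z$ is continuous with values in $L^2$. The $\widetilde L^\infty$ bounds make the dyadic series converge uniformly in time. Hence $\pa g\in C^0H^{m'-1}_{loc}$ and $Y\in C^0H^{m-1}_{loc}$. By interpolation, $\Phi$ and all the functions $F$ are continuous in $H^{m_1}_{ul}$ for every $m_1<m$.

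Now apply lemma \ref{elliptic} to $v(t)-v(t')$, with coefficients $a(t')$. By \eqref{divcurl}, the sources consist of increments of $FY+F$ and of the term $(a(t')-a(t))Dv(t)$. By \eqref{prod2} they tend to zero in $H^{m-1}(B_2)$ as $t\to t'$. Thus $Dv\in C^0H^{m-1}_{loc}$, and \eqref{algebraic} gives $\pa\Phi\in C^0H^{m-1}_{loc}$. The assertions about $\pa_t^2g$ follow from \eqref{waveg}.
\end{proof}

\subsection{Propagation of the gauge.}
We work with the approximations $\Phi_n$, so that the Bianchi identity is only used for smooth metrics.

\begin{prop}\label{propagation}
The solution of proposition \ref{limit} satisfies $H=0$.
\end{prop}

\begin{proof}
For a smooth solution, \eqref{divT} and \eqref{redmass} give $\nabla^\al T_{\al\be}=-rh\,u_\be u^\al H_\al$. The divergence of \eqref{redE2} is therefore
\[
\nabla^\al\nabla_\al H_\be+R_\be^{\ \al}H_\al=2\K\,rh\,u_\be u^\al H_\al .
\]
Write this in coordinates and eliminate $\pa_t^2g$ by means of \eqref{waveg}. With $P$ the localized wave operator of $g_n$ and $W=1+|\pa\Phi_n|$, we find on $B_2$
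\[
|P(\chi H_n)|\le C\big(|\chi H_n|\,|D(\tilde\chi\pa g_n)|+W|\pa H_n|+W^2|H_n|\big).
\]
This has the form \eqref{diffg}, with constants independent of $n$. The argument of proposition \ref{difference} and proposition \ref{data} give
\[
\|H_n\|_{L^\infty H^1_{ul}}\le C\|\pa_tH_n(0)\|_{L^2_{ul}}\to0 .
\]
Since $H_n\to H$ in $C^0([0,T],H^1_{ul})$, the claim follows.
\end{proof}

\subsection{Solution to the original system.}

\begin{proof}[Proof of theorem \ref{main}]
Let $\Phi$ be given by proposition \ref{limit}. As $H=0$, equations \eqref{redE} and \eqref{redmass} reduce to \eqref{einstein} and \eqref{mass}. All the equations hold in $C^0([0,T],L^2_{ul})$. By \eqref{gaugedata}, $\Phi$ is a development of the given data. It takes values in $\cC$, and $u$, being a smooth function of $\Phi$, has the same regularity as $\Phi$. Each $\vs_n$ is constant along the flow lines of $u_n$ and $J_n\vs_0\ge\inf\vs_0$, so $\vs\ge\inf\vs_0$. The rest of (a) and (b) is proposition \ref{limit}. Any development with $H=0$ solves the reduced system, so (c) follows from proposition \ref{difference}.
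\end{proof}

\section{Proof of theorem \ref{counter}.}\label{proof2}

A fluid at rest with constant pressure is a solution, whatever its entropy. We choose the entropy so that a thin tube traps a packet of sound waves, and then compare the packet with the nonlinear solution.

\subsection{The background.}
Write $x=(y,z)\in\RR^2\times\RR$. By \eqref{range} there is $\al$ with $s-\frac32<\al<\frac2{\sigma+1}$, and then $\frac12<\al<\frac23$. For $\la=2^n\to\infty$ put
\[
\ve=\la^{-\al},\qquad b=\la^{-1}\ve^{-2},\qquad R=\ve\la^\eta,\qquad N=\log\la,\qquad E=N\la^{-3/2}\ve .
\]
Here $\eta\in(0,\al)$ is so small that
\[
b^2R^{3-\sigma}=\la^{(\sigma+1)\al-2+(3-\sigma)\eta}\to0 .
\]
Near $(r_*,\vs_*)$ we may use $(p,\vs)$ as thermodynamic variables. Let $\zeta\in C_c^\infty(-2,2)$ equal one on $[-1,1]$, and set $f=b^2|y|^2\zeta(|y|/R)\zeta(z)$. By scaling,
\[
\|f\|_{H^\sigma}+\|f\|_{C^{1,\sigma-2}}\le Cb^2R^{3-\sigma}\to0 .
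\]
Since $(\pa\nu/\pa\vs)_p\ne0$, for large $\la$ the equation
\[
\nu(p_*,\bar\vs)^{-2}=\nu_*^{-2}(1-f)
\]
defines $\bar\vs$ as a smooth function of $f$, and $\bar\vs\to\vs_*$ in $H^\sigma\cap C^{1,\sigma-2}$. Let $\bar\nu$ and $\bar e$ be the values of $\nu$ and $rh$ at $(p_*,\bar\vs)$.

\subsection{The trapped wave.}
Fix a non-zero $\varphi\in C_c^\infty(1,2)$ and define
\begin{gather*}
\Theta(y,z)=\int\varphi(k)e^{ikz-k|y|^2/2}\,dk,\\
\psi=N\la^{-2}\operatorname{Re}\Big[e^{-i\nu_*bt}\,\Theta\big(y/\ve,\la(z-\nu_*t)\big)\Big],\qquad 0\le t\le1/N .
\end{gather*}
The function $\Theta$ is Schwartz. Thus, outside $\{|y|\le R,\ |z|\le1\}$, $\psi$ and its derivatives are smaller than any power of $\la^{-1}$, even with polynomial weights. We may therefore multiply $\psi$ by a fixed cutoff and regard it as a function on $\Si$, without affecting the estimates below.

As $b=o(\la)$ and $\ve^{-1}\le\la$, scaling gives
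\begin{equation}\label{psi}
\begin{gathered}
\|\pa^j\psi\|_{L^\infty}\le C_jN\la^{j-2},\qquad \|\pa^j\psi\|_{L^2}\le C_j\la^{j-1}E,\qquad \|\psi\|_{L^1}\le CE^2/N,\\
\|\pa_t\psi+\nu_*\pa_z\psi\|_{L^2}=o(E),\qquad \|\pa_z\psi\|_{L^2}\ge c_0E,
\end{gathered}
\end{equation}
with $c_0>0$. For the last bound, note that $\Theta$ has only positive frequencies in $z$, so that taking the real part halves the square of the $L^2$ norm.

The function $\psi$ is built from the modes $\phi_K=\exp(iKz-i\nu_*(K+b)t-Kb|y|^2/2)$ with $K=\la k$. A direct computation gives
\[
\big(\nu_*^{-2}(1-b^2|y|^2)\pa_t^2-\Delta\big)\phi_K=b^2\big((2Kb+b^2)|y|^2-1\big)\phi_K .
\]
Here $(2Kb+b^2)|y|^2=(2k+b/\la)|y/\ve|^2$, and $b^2/\la=\la^{4\al-3}\to0$. Consequently
\begin{equation}\label{quasi}
\|\bar\nu^{-2}\pa_t^2\psi-\Delta\psi\|_{L^2}\le Cb^2\la^{-1}E=o(E).
\end{equation}

Define an approximate solution $\widetilde U$ by
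\[
\tilde p=p_*-\pa_t\psi,\qquad \tilde\vs=\bar\vs,\qquad \tilde v=\bar e^{-1}D\psi .
\]
Then $\widetilde U\to(r_*,\vs_*,0)$ uniformly and $|\pa\widetilde U|\le CN$. On flat space-time the right sides of \eqref{sym2} vanish. With the coefficients evaluated at $(p_*,\bar\vs,0)$, the left sides become
\[
(\bar e\bar\nu^2)^{-1}\pa_t\tilde p+\operatorname{div}\tilde v\qquad\text{and}\qquad\bar e\,\pa_t\tilde v+D\tilde p .
\]
The second expression is zero. The first is $o(E)$ in $L^2$, by \eqref{quasi} and because $D\bar e\to0$ uniformly. Evaluating the coefficients at $\widetilde U$ instead produces an error $O(N|\pa\psi|)$. The error in \eqref{entropy} is $\tilde v\cdot D\bar\vs$, which is $o(E)$ in $L^2$. Altogether,
\begin{equation}\label{residual}
\|A^\al(\widetilde U)\pa_\al\widetilde U\|_{L^2}\le CNE .
\end{equation}

\subsection{The nonlinear solution.}
For large $n$, take as data
\[
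p_0=\tilde p(0),\qquad \vs_0=\bar\vs,\qquad v_0=(r_*h_0)^{-1}D\psi(0).
\]
The form $h_0v_0$ is exact, so $\omega(0)=0$. Since $\|\pa\psi(0)\|_{H^s}\le C\la^sE=CN\la^{s-3/2-\al}\to0$, the data converge as stated in the theorem. Both $r_*h_0$ and $\bar e$ tend uniformly to $r_*h_*$, so $\|U(0)-\widetilde U(0)\|_{L^2}=o(E)$.

Suppose that solutions $U=U_n$ with the stated bounds exist. Then $\pa U$ and $\pa\widetilde U$ are bounded in $L^1([0,1/N],L^\infty)$, uniformly in $n$. We have
\[
A^\al(\widetilde U)\pa_\al(U-\widetilde U)=\big(A^\al(\widetilde U)-A^\al(U)\big)\pa_\al U-A^\al(\widetilde U)\pa_\al\widetilde U .
\]
The energy inequality and \eqref{residual} give
\[
\|(U-\widetilde U)(t)\|_{L^2}\le C\big(o(1)+Nt\big)E,\qquad 0\le t\le 1/N,
\]
and the same bound follows for $p-\tilde p$. By \eqref{psi},
\[
-\int_\Si\psi\,\pa_zp=\int_\Si(p-p_*)\pa_z\psi\ge\nu_*c_0^2E^2-C\big(o(1)+Nt\big)E^2 .
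\]
Since $\|\psi\|_{L^1}\le CE^2/N$, there is $c_1>0$ such that $\|\pa_zp(t)\|_{L^\infty}\ge c_1N$ for almost every $t\le c_1/N$ and all large $n$. Hence
\[
\|\pa_zp\|_{L^qL^\infty}\ge c_1^{1+1/q}N^{1-1/q}\to\infty .
\]
As $|\pa p|\le C|\pa U|$, this is a contradiction. \qed

\section{Further remarks.}\label{further}

Rough solutions of the constraints are easy to produce. Let $\Si=\RR P^3$, with a round metric of scalar curvature $2\K\varrho_*>0$, and take $\kappa=0$, $v_0=0$ and constant entropy. The linearization of $\phi\mapsto R_{\phi^4g'}$ at $\phi=1$ and at the round metric is invertible from $H^s$ to $H^{s-2}$, because its kernel on the sphere consists of odd functions. By the implicit function theorem, $R_{\phi^4g'}=2\K\varrho_0$ can be solved for all $(g',\varrho_0)$ close in $H^s$ to the round data. The conformal class and the density can thus be chosen with no regularity beyond $H^s$.

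For non-compact $\Si$, continuity in time at top order is asserted in $H^s_{loc}$, whereas \cite{D} states it in $H^s_{ul}$. The stronger property cannot hold in our generality. On Minkowski space, constant $p$ and $u$ together with $\vs=\vs_0(x-tV)$ form a solution, and translations do not act continuously on $H^s_{ul}$. For compact $\Si$ there is no difference.

Theorem \ref{counter} also bears on the theory for $s>2$. For every $\sigma\in(2,3)$, condition \eqref{range} holds for some $s>2$. So entropy in $H^\sigma$ with $\sigma<3$ does not suffice to bound $\pa U$ in $L^2L^\infty$ for all $s>2$. Extending a conjecture of Wang, Andersson and Zhang \cite{AZ} expect well-posedness for $s>2$ with vorticity in $H^{3/2+}$ and entropy in $H^{5/2+}$. For $s<2+\frac1{14}$, the relativistic version of that statement cannot come with such a bound.

Several questions remain open. Theorem \ref{counter} disproves an estimate, not the existence of solutions, and it is proved only for $\K=0$. We do not know what happens for $(1+\sqrt{57})/4\le s\le13/6$. Uniqueness is proved in wave gauge only. By interpolation, proposition \ref{difference} gives continuous dependence in $H^{s'}_{ul}$, $s'<s$, on sets of data satisfying the hypotheses of theorem \ref{main} uniformly, but we have not treated $s'=s$. Finally, as in \cite{D}, the density is bounded away from zero.

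\appendix

\section{The uniformly local spaces.}\label{spaces}

Bounded geometry means that $(\Si,\gamma)$ is complete, has positive injectivity radius, and that its curvature and all covariant derivatives of the curvature are bounded. There is then a family of rescaled normal charts, defined on the ball $B_4\subset\RR^3$, with the following properties. The images of $B_1$ cover $\Si$, each chart meets a bounded number of others, and the transition maps and the components of $\gamma^{\pm1}$ have uniformly bounded derivatives of every order. For $X=H^m$, $L^2$ or $C^\de$, and a tensor field $f$, put
\[
\|f\|_{X_{ul}}=\sup\|f\|_{X(B_1)},\qquad \|f\|_{L^q_IX_{ul}}=\sup\|f\|_{L^q(I,X(B_1))},
\]
the suprema being over all charts. The time interval $I$ is omitted when it is clear. Replacing $B_1$ by $B_3$ gives equivalent norms. For a bounded field $f$ the same is true of $1+\|\pa f\|$, although $\pa f$ is not a tensor. We fix cutoffs with values in $[0,1]$: $\chi\in C_c^\infty(B_2)$ equal to one on $B_1$, and $\tilde\chi\in C_c^\infty(B_3)$ equal to one on $B_2$.

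For $m\ge2$, on $\RR^3$ or on a ball,
\begin{align}
\|f_1f_2\|_{H^{m-1}}&\le C\big(\|f_1\|_{L^\infty}\|f_2\|_{H^{m-1}}+\|f_1\|_{H^{m-1}}\|f_2\|_{L^\infty}\big),\label{prod1}\\
\|f_1f_2\|_{H^{m-1}}&\le C\big(\|f_1\|_{L^\infty}\|f_2\|_{H^{m-1}}+\|f_1\|_{H^{m-1/2}}\|f_2\|_{H^1}\big).\label{prod2}
\end{align}
Both are cases of the fractional Leibniz rule, the second combined with $H^{1/2}\subset L^3$ and $H^1\subset L^6$. If $\Phi$ takes values in a fixed compact subset of $\cA$, then on a ball, for $m\ge1$, we have Moser's estimate
\begin{equation}\label{moser}
\|F(x,\Phi)\|_{H^m}\le C(1+\|\Phi\|_{H^m}).
\end{equation}
See \cite[Chapter 2]{Taylor}.

\section{The linear estimates.}\label{linear}

Here $I$ is an interval with left endpoint $t_0$ and $|I|\le1$, space-time norms are over $I\times\RR^3$, and $s,\de$ are as in theorem \ref{main}. Let $\Delta_\la$, $\la=1,2,4,\dots$, be the inhomogeneous Littlewood-Paley projections in $x$. Write $f_\la=\Delta_\la f$ and, following \cite{BCD},
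\[
\|f\|_{\widetilde L^\infty H^m}^2=\sum_\la\la^{2m}\|f_\la\|^2_{L^\infty L^2}.
\]
This norm controls that of $L^\infty H^m$. We need two standard commutator estimates, the second for $m\ge2$:
\begin{gather}
\|[c,\Delta_\la]Df\|_{L^2}\le C\|Dc\|_{L^\infty}\|f\|_{L^2},\label{comm0}\\
\Big(\sum_\la\la^{2m-2}\|[c,\Delta_\la]Df\|_{L^2}^2\Big)^{\frac12}\le C\big(\|Dc\|_{L^\infty}\|f\|_{H^{m-1}}+\|f\|_{L^\infty}\|Dc\|_{H^{m-1}}\big).\label{comm}
\end{gather}
To check them, let $c'$ be the sum of the $c_\mu$ with $\mu>\max\{1,\la/32\}$, and write
\[
[c,\Delta_\la]Df=[c-c',\Delta_\la]Df+c'Df_\la-D\Delta_\la(c'f)+\Delta_\la(fDc').
\]
The first two terms are bounded in $L^2$ by $C\|Dc\|_{L^\infty}\sum_{\mu\sim\la}\|f_\mu\|_{L^2}$. The last two are bounded both by $C\|Dc\|_{L^\infty}\|f\|_{L^2}$ and by $C\|f\|_{L^\infty}\|Dc'\|_{L^2}$. Summation in $\la$ gives \eqref{comm}, since $m>1$.

\subsection{Wave equations.}
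Consider operators
\begin{equation}\label{P}
P=\pa_t^2+2b^i\pa_i\pa_t+(b^ib^j-e^{ij})\pa_i\pa_j,\qquad |b|\le\Lambda,\quad \Lambda^{-1}\le(e^{ij})\le\Lambda .
\end{equation}
Let $\mathbf c$ denote the coefficients of $P$. Constants may depend on $\Lambda$. We quote the main estimate of \cite{T}. The case $|I|<1$ follows from the case $|I|=1$ by scaling.

\begin{theorem}[Tataru]\label{tataru}
Let $2<q<\infty$ and $\frac1q+\frac1{\tilde q}=\frac12$. If $\mu\ge1$ and $\|\pa^2\mathbf c\|_{L^1L^\infty}\le\mu^2$, then
\[
\big\||D|^{1-2/q}\phi\big\|_{L^qL^{\tilde q}}\le C\big(\mu^{1/q}\|\pa\phi\|_{L^\infty L^2}+\mu^{1/q-1}\|P\phi\|_{L^1L^2}\big).
\]
\end{theorem}

In the next three lemmas we assume only that $\|\pa(b,e)\|_{L^1L^\infty}\le1$. Differentiating $\int|\pa_t\phi+b\cdot D\phi|^2+e^{ij}\pa_i\phi\,\pa_j\phi$ gives the energy inequality
\begin{equation}\label{energy}
\|\pa\phi\|_{L^\infty L^2}\le C\big(\|\pa\phi(t_0)\|_{L^2}+\|P\phi\|_{L^1L^2}\big).
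\end{equation}
The first lemma is the estimate of \cite{T} with a loss of $1/6$ of a derivative, in the form that we need.

\begin{lemma}\label{dyadic}
Let $\cN_\la=\|\pa\phi_\la\|_{L^\infty L^2}+\|P\phi_\la\|_{L^1L^2}$. For every $\ve>0$,
\[
\|\pa\phi_\la\|_{L^2L^\infty}\le C_\ve\la^{7/6+\ve}\cN_\la .
\]
\end{lemma}

\begin{proof}
Let $\ell=c_0/\la$, with $c_0$ small and to be chosen. If $\la=1$ or $|I|\le\ell$, Bernstein's inequality suffices, so assume otherwise. Extend $(b,e)$ in time by repeated even reflection, and mollify in $(t,x)$ at the scale $\la^{-2/3}$ with a non-negative kernel. The resulting operator $P'$ is of the form \eqref{P}, and on $I$
\[
\|\pa^2\mathbf c'\|_{L^1L^\infty}\le C\la^{2/3},\qquad\|\mathbf c-\mathbf c'\|_{L^1L^\infty}\le C\la^{-2/3}.
\]
Since $P-P'$ does not contain $\pa_t^2$, we get $\|P'\phi_\la\|_{L^1L^2}\le C\la^{1/3}\cN_\la$. Theorem \ref{tataru} with $\mu=C\la^{1/3}$ and Bernstein's inequality give
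\[
\la\|\phi_\la\|_{L^qL^\infty}\le C\la^{\frac32-\frac2{3q}}\cN_\la .
\]
Taking $q$ close to $2$ proves the estimate for $\la\phi_\la$, and hence for $D\phi_\la$.

For the time derivative, divide $I$ into intervals $J$ with $\ell/2\le|J|\le\ell$. By Taylor's formula,
\[
\|\pa_t\phi_\la\|_{L^2_JL^\infty}\le C\big(\ell^{-1}\|\phi_\la\|_{L^2_JL^\infty}+\ell^{1/2}\|\pa_t^2\phi_\la\|_{L^1_JL^\infty}\big).
\]
Solving \eqref{P} for $\pa_t^2\phi_\la$ and projecting to frequencies comparable to $\la$, we find
\[
\|\pa_t^2\phi_\la\|_{L^\infty}\le C\big(\la\|\pa\phi_\la\|_{L^\infty}+\la^{3/2}\|P\phi_\la\|_{L^2}\big).
\]
Therefore
\[
\ell^{1/2}\|\pa_t^2\phi_\la\|_{L^1_JL^\infty}\le Cc_0\|\pa\phi_\la\|_{L^2_JL^\infty}+C\la\|P\phi_\la\|_{L^1_JL^2}.
\]
For small $c_0$ the time derivative on the right is absorbed. Square and sum over $J$.
\end{proof}

\begin{lemma}\label{wave}
Let $\phi$ be smooth and compactly supported in $x$. For $m\ge2$ put
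\[
\mathcal E_m=\|\pa\phi(t_0)\|_{H^{m-1}}+\int_I\big(\|P\phi\|_{H^{m-1}}+\|\pa\phi\|_{L^\infty}\|D\mathbf c\|_{H^{m-1}}\big)\,dt .
\]
Then $\|\pa\phi\|_{\widetilde L^\infty H^{m-1}}\le C_m\mathcal E_m$ and $\|\pa\phi\|_{L^2C^\de}\le C\mathcal E_s$.
\end{lemma}

\begin{proof}
We have $P\phi_\la=\Delta_\la P\phi+[\mathbf c,\Delta_\la]D\pa\phi$. Apply \eqref{energy} to $\phi_\la$ and sum, using Minkowski's inequality and \eqref{comm}. The term $\|D\mathbf c\|_{L^\infty}\|\pa\phi\|_{H^{m-1}}$ is removed by Gronwall's inequality. This gives $\sum_\la\la^{2m-2}\cN_\la^2\le C_m\mathcal E_m^2$, which contains the first estimate. By lemma \ref{dyadic},
\[
\|\pa\phi\|_{L^2C^\de}\le C\sum_\la\la^{\de+13/6+\ve-s}\,\mathcal E_s,
\]
and the series converges for small $\ve$.
\end{proof}

\begin{lemma}\label{potential}
Let $\phi$ be vector valued, with $(\phi,\pa_t\phi)\in L^\infty(H^2\times H^1)$. Suppose that
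\[
|P\phi|\le|\phi|\,|Df|+|S|,\qquad \|f\|_{L^\infty H^{s-1}}+\|f\|_{L^2C^\de}\le B,\qquad S\in L^1L^2 .
\]
If $|I|$ is small in terms of $B$ and $\Lambda$, then
\[
\|(\phi,\pa_t\phi)\|_{L^\infty(H^1\times L^2)}\le C\big(\|(\phi,\pa_t\phi)(t_0)\|_{H^1\times L^2}+\|S\|_{L^1L^2}\big).
\]
\end{lemma}

\begin{proof}
The quantity $\cN=\|(\phi,\pa_t\phi)(t_0)\|_{H^1\times L^2}+\|P\phi\|_{L^1L^2}$ is finite, and by \eqref{energy} it controls the left side. By \eqref{comm0}, $\cN_\la\le C\cN$. Lemma \ref{dyadic}, and Bernstein's inequality for the lowest block, give $\|\phi_{\le\la}\|_{L^2L^\infty}\le C\la^{1/6+\ve}\cN$. Thus, component by component,
\begin{align*}
\|\phi\,Df\|_{L^2L^2}&\le\sum_\la\big(\|\phi_{\le\la}\|_{L^2L^\infty}\|Df_\la\|_{L^\infty L^2}+\|\phi_{>\la}\|_{L^\infty L^2}\|Df_\la\|_{L^2L^\infty}\big)\\
&\le CB\cN\sum_\la\big(\la^{13/6+\ve-s}+\la^{-\de}\big)\le CB\cN .
\end{align*}
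Hence $\|P\phi\|_{L^1L^2}\le CB|I|^{1/2}\cN+\|S\|_{L^1L^2}$, and the first term is absorbed.
\end{proof}

\subsection{Transport and div-curl systems.}

\begin{lemma}\label{transport}
Let $\cV=\pa_t+V\cdot D$, with $\|DV\|_{L^1L^\infty}\le1$, and let $f$ be smooth and compactly supported in $x$. For $m\ge2$,
\begin{align*}
\|f\|_{\widetilde L^\infty H^{m-1}}&\le C_m\Big(\|f(t_0)\|_{H^{m-1}}+\int_I\big(\|\cV f\|_{H^{m-1}}+\|f\|_{L^\infty}\|DV\|_{H^{m-1}}\big)dt\Big),\\
\|f\|_{L^\infty C^\de}&\le C\big(\|f(t_0)\|_{C^\de}+\|\cV f\|_{L^1C^\de}\big).
\end{align*}
\end{lemma}

\begin{proof}
The first estimate follows from the $L^2$ inequality for $f_\la$ and from \eqref{comm}, as in lemma \ref{wave}. For the second, integrate along the flow of $V$. The flow and its inverse have Lipschitz constant at most $\exp(1)$.
\end{proof}

\begin{lemma}\label{elliptic}
Let $\Lambda^{-1}\le(a^{ij})\le\Lambda$ and $\|a\|_{H^2(B_2)}\le L$. For a one-form $v$ put $f=(a^{ij}\pa_iv_j,\ \pa_iv_j-\pa_jv_i)$. If $v\in H^m(B_2)$ with $m\ge2$, respectively $v\in C^{1,\de}(B_2)$, then
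\begin{align*}
\|Dv\|_{H^{m-1}(B_1)}&\le C\big(\|f\|_{H^{m-1}}+\|v\|_{H^{m-1}}+(1+\|a\|_{H^{m-1/2}})\|v\|_{H^2}\big),\\
\|Dv\|_{C^\de(B_1)}&\le C\big(\|f\|_{C^\de}+\|v\|_{C^\de}\big).
\end{align*}
The norms on the right are over $B_2$, and $C$ depends only on $\Lambda,L,m,\de$.
\end{lemma}

\begin{proof}
Fix $x_0\in B_1$. For $\xi\ne0$ the symbol $w\mapsto(a^{ij}(x_0)\xi_iw_j,\ \xi\wedge w)$ is injective, so it has a smooth left inverse which is homogeneous of degree $-1$. Applying this inverse to each dyadic block with $\la\ge2$ gives, for $X=H^{m-1}(\RR^3)$ or $C^\de(\RR^3)$,
\[
\|Dw\|_X\le C\big(\|a^{ij}(x_0)\pa_iw_j\|_X+\|dw\|_X+\|w\|_X\big).
\]
Take $w=\zeta v$, where $\zeta$ and $\tilde\zeta$ are cutoffs at scale $\rho$ around $x_0$, with $\tilde\zeta=1$ on the support of $\zeta$. Put $a'=\tilde\zeta(a-a(x_0))$. Then
\[
a^{ij}(x_0)\pa_iw_j=\zeta a^{ij}\pa_iv_j+a^{ij}v_j\pa_i\zeta-a'^{\,ij}\pa_iw_j .
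\]
Since $H^2\subset C^{1/2}$, we have $\|a'\|_{C^\de}\le CL\rho^{1/2-\de}$. For small $\rho$ the last term is therefore absorbed when $X=C^\de$. When $X=H^{m-1}$, estimate \eqref{prod2} shows that it is absorbed up to $C_\rho(1+\|a\|_{H^{m-1/2}})\|v\|_{H^2}$. The remaining terms are bounded by the stated right sides, using \eqref{prod2} again in the Sobolev case. Finitely many such balls cover $B_1$.
\end{proof}

\end{document}
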